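\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\Mat}{\mathbb R^{N\times n}}
\newcommand{\A}{\mathbb A}
\newcommand{\I}{\mathbf I}
\newcommand{\Fb}{\bar{\mathcal F}}
\newcommand{\Ex}{\mathcal E}
\newcommand{\T}{\mathfrak T}
\newcommand{\df}{\mathfrak d}
\newcommand{\q}{{\bar q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rr}{\varrho}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}

\title[Quasiconvexity and linear potentials]{Quasiconvexity and partial regularity via linear potentials:\\ a necessary and sufficient condition}
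\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B65, 31C45, 49N60}
\keywords{Quasiconvexity, Riesz potential, measure data, $(p,q)$-growth}

\begin{document}

\begin{abstract}
Relaxed minimizers of degenerate or singular quasiconvex integrals with $(p,q)$-growth, $1<p\le q\le np/(n-1)$, and a measure datum $\mu$ are of class $C^1$ in an open set of full measure, provided the linear Riesz potential of $|\mu|$ is continuous in such a set. Among conditions on the size of the datum, this one is also necessary. In contrast, for general integrands the corresponding pointwise gradient estimate fails for the linear potential, and for every nonlinear potential with exponent below $2n/(n+2)$.
\end{abstract}

\maketitle

\section{Introduction}

We identify the exact size condition on the datum $\mu$ under which the minimizers of
\begin{equation}\label{fun}
w\mapsto\int_\Omega F(Dw)\,dx-\langle\mu,w\rangle
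\end{equation}
are continuously differentiable in an open set of full measure. Here $\Omega\subset\R^n$, $n\ge2$, is a bounded Lipschitz domain, and $F\colon\Mat\to\R$ is quasiconvex with $|z|^p\lesssim F(z)\lesssim1+|z|^q$. The datum $\mu$ is a finite $\R^N$-valued measure on $\Omega$, extended by zero, that belongs to $W^{-1,p'}_{\rm loc}(\Omega)$. Since $q$ may exceed $p$, the integral is replaced by its Lebesgue--Serrin--Marcellini extension
\begin{equation}\label{relax}
\Fb(w;U):=\inf\Big\{\liminf_j\int_UF(Dw_j)\,dx:\ w_j\in W^{1,q}_{\rm loc}(U),\ w_j\rightharpoonup w\text{ in }W^{1,p}(U)\Big\}.
\end{equation}

For the Poisson equation, the gradient is continuous when the truncated linear Riesz potential
\[
\I_1^\mu(x,r):=\int_0^r\frac{|\mu|(B_t(x))}{t^{n-1}}\,\frac{dt}t
\]
tends to zero with $r$, locally uniformly in $x$. Data in the Lorentz space $L(n,1)$ have this property. Kuusi \& Mingione \cite{KM2} proved the same criterion for the $p$-Laplace system with $p>2$. For general systems only partial regularity can be expected, and the known criteria \cite{KM1,BY} are stated for $\mu=f\,dx$ in terms of the larger potential
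\[
\I^f_{1,m}(x,r):=\int_0^r\Big(\fint_{B_t(x)}|f|^m\,dy\Big)^{1/m}dt .
\]
The exponent $m>1$ is taken so large that $f$ can be handled by energy estimates. For $p\ge2$ this means $m>2n/(n+2)$.

The quasiconvex case is due to De Filippis \cite[Theorem 1]{DF}. She proved that if $2\le p\le q<p+1/n$ and $\I^f_{1,m}(\cdot,r)\to0$ locally uniformly for such an $m$ (with $m>3/2$ if $n=2$), then relaxed minimizers are $C^1$ in an open set of full measure. De Filippis \& Stroffolini \cite{DS} treated $1<p<2$, $q/p<1+1/(2n)$, again with a nonlinear potential. We reach the linear potential and show that it is the right one.

\begin{definition}\label{def}
A map $u\in W^{1,p}(\Omega,\R^N)$ is a relaxed local minimizer of \eqref{fun} if each point of $\Omega$ has an open neighborhood $U\subset\Omega$ such that $\Fb(u;U)<\infty$ and $\Fb(u;U)\le\Fb(u+\varphi;U)-\langle\mu,\varphi\rangle$ for all $\varphi\in W^{1,p}$ with compact support in $U$.
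\end{definition}

This includes the minimizers of \cite{DF,DS}. Let $\Omega_u$ be the largest open subset of $\Omega$ in which $u$ is $C^1$. Let $\Omega^\mu$ be the largest open subset of $\Omega$ in which $\I_1^\mu(\cdot,r)\to0$ locally uniformly as $r\to0$. We have
\[
(n-1)\I_1^\mu(x,r)=\int\big(|x-y|^{1-n}-r^{1-n}\big)_+\,d|\mu|(y).
\]
Hence, by Dini's theorem, $\Omega^\mu$ is also the largest open subset in which $x\mapsto\int|x-y|^{1-n}d|\mu|(y)$ is finite and continuous. The assumptions on $F$ are listed in Section \ref{ass}. They are implied by those of \cite{DF}, and they allow all exponents $1<p\le q\le np/(n-1)$.

\begin{theorem}\label{t1}
Assume \eqref{growth}--\eqref{origin} and let $u$ be a relaxed local minimizer of \eqref{fun}. Then $|\Omega^\mu\setminus\Omega_u|=0$. In particular, if
\begin{equation}\label{riesz}
\lim_{r\to0}\I_1^\mu(x,r)=0\qquad\text{locally uniformly in }x\in\Omega,
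\end{equation}
then $Du$ is continuous in an open subset of $\Omega$ of full measure.

If $q<np/(n-1)$, then for each $M>0$ there is $\eps>0$, depending only on $n,N,p,q,F,M$, with the following property. If $B=B_r(x_0)\Subset\Omega^\mu\cap U$, with $U$ as in Definition \ref{def}, and
\[
|(Du)_B|\le M,\qquad\fint_B|Du-(Du)_B|^p\,dx+\sup_{x\in B}\I_1^\mu(x,2r)\le\eps,
\]
then $x_0\in\Omega_u$.
\end{theorem}

Condition \eqref{riesz} admits singular measures, for instance all those with $|\mu|(B_r)\le cr^{n-1}|\log r|^{-2}$ for small $r$. It also admits the function $f(x)=\sum_i2^{-i}h(x_1-a_i)e_1$, where $\{a_i\}$ is dense in $\R$ and $h(t)=|t|^{-1}|\log|t||^{-3}\one_{\{|t|<1/2\}}$. For this $f$, the potential $\I^f_{1,m}$ is infinite at every point of $\Omega$, for every $m>1$.

The hypothesis on the datum cannot be weakened, and this is true for each integrand separately. For this statement we also require $F(0)=0$, as in the main assumptions of \cite{DF}.

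\begin{theorem}\label{t2}
Assume \eqref{growth}--\eqref{origin} and $F(0)=0$. For a finite nonnegative measure $\nu\in W^{-1,p'}(\Omega)$ the following are equivalent.
\begin{itemize}
\item[(i)] The potential $x\mapsto\int|x-y|^{1-n}d\nu(y)$ is finite and continuous in an open subset of $\Omega$ of full measure.
\item[(ii)] For every $\mu$ with $|\mu|\le\nu$, every relaxed local minimizer of \eqref{fun} is $C^1$ in an open subset of $\Omega$ of full measure.
\end{itemize}
If {\rm(i)} fails, then {\rm(ii)} fails for a minimizer of a Dirichlet problem with linear boundary values.
\end{theorem}

In \cite{KM1,DF} continuity is deduced from a pointwise estimate. For $p=q=2$ and $m>2n/(n+2)$ it reads
\begin{equation}\label{pointwise}
|Du(x_0)-(Du)_{B_r(x_0)}|\le c\Big(\fint_{B_r(x_0)}|Du-(Du)_{B_r(x_0)}|^2dx\Big)^{1/2}+c\,\I^f_{1,m}(x_0,r),
\end{equation}
and it holds when the right-hand side is small. One would like to have \eqref{pointwise} with $m=1$. This is false, and the threshold $2n/(n+2)$ cannot be lowered at all.

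\begin{theorem}\label{t3}
Let $n=N\ge3$ and $1\le m<2n/(n+2)$. There is a smooth integrand $F$, equal to $|z|^2/2$ near the origin, with ${\rm Id}\le\partial^2F\le c\,{\rm Id}$ and $|z||\partial^3F(z)|\le c$, for which the following holds. There are smooth maps $u_k,f_k$ on $\R^n$ such that $u_k$ is a local minimizer of \eqref{fun} with $\mu=f_k\,dx$ and
\[
\int_{\R^n}|Du_k|^2dx+\I^{f_k}_{1,m}(0,\infty)\to0,\qquad|Du_k(0)|\ge\tfrac12 .
\]
\end{theorem}

\subsection{Quasiconvexity and $(p,q)$-growth}
Partial regularity for quasiconvex integrals begins with Evans \cite{Ev}, and the degenerate case was treated by Duzaar \& Mingione \cite{DM}. The extension \eqref{relax} was studied by Marcellini \cite{Mar} and by Fonseca \& Mal\'y \cite{FM}. For $q>np/(n-1)$ it may differ from the original integral even on smooth maps \cite{Mal}. For $\mu=0$, Schmidt \cite{Sch} proved partial regularity of relaxed minimizers when $q<p+\min\{2,p\}/(2n)$. Gmeineder \& Kristensen \cite{GK} reached $q<\min\{np/(n-1),p+1\}$ for nondegenerate integrands. They also allow signed integrands and $p=1$, which we do not consider. For nonzero data, the potential of \cite{DF} is still the one used in the recent small data theory of Campos Cordero \& Kristensen \cite{CK}.

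\subsection{The method}
By Theorem \ref{t3}, an iteration that sees the datum only through its potential at one point cannot work for $m=1$. We use the uniformity in \eqref{riesz} through the Meyers--Ziemer inequality, which makes $\mu$ a small functional on $W^{1,1}$. A Lipschitz truncation of the minimizer then costs an amount that is \emph{linear} in the energy carried by large gradients. A duality argument turns this into a comparison with a solution of an almost linear system that has the \emph{same datum} $\mu$. Combined with a level set estimate, the comparison shows that the energy carried by large gradients decays geometrically, with no error term from $\mu$ (Lemma \ref{comp}). The datum enters the excess decay only through the almost linear system, where $L^s$ estimates with $s$ close to one are available. No Euler--Lagrange system for $u$ is used in the proof of Theorem \ref{t1}.

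Several tools are borrowed. The smoothing operator comes from \cite{FM}, and its use on good spheres from \cite{Sch,GK}. We estimate it by Hedberg's splitting \cite{He}. The level set argument is that of Gehring \cite{Ge}. Lipschitz truncation is used for harmonic approximation in \cite{DSV}, and the alternative between a degenerate and a nondegenerate regime follows \cite{DM}. The map in Theorem \ref{t3} is modelled on De Giorgi's example \cite{DG}; see \cite{SY} for singular solutions of autonomous convex problems.

\section{Preliminaries, notation, assumptions}

\subsection{Notation}
Balls without a specified center are concentric, $(g)_B=\fint_Bg$, and $\mathcal M$ is the Hardy--Littlewood maximal operator. We usually omit $dx$. The class $\Lip_0(B)$ consists of the Lipschitz maps that vanish outside $B$. Unless stated otherwise, constants depend only on $n,N,p,q,F$ and on the bound $M$ below. For $B=B_r(x_0)$ put
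\[
\theta(B):=r^{1-n}|\mu|(B),\qquad\kappa(B):=\sup_{x\in B}\I_1^\mu(x,2r).
\]
The quantity $\kappa$ is monotone under inclusion, and
\begin{equation}\label{sum}
\sum_{k\ge0}\theta(B_{\tau^kr}(x))\le c(n)\,\I_1^\mu(x,2r)\qquad\text{for }0<\tau\le1/2.
\end{equation}
In particular $|\mu|(B\cap B_t(y))\le c\kappa(B)t^{n-1}$ for all $y$ and $t$. The inequality of Meyers \& Ziemer \cite{MZ} therefore gives
\begin{equation}\label{mz}
|\langle\mu,\varphi\rangle|\le c\,\kappa(B)\int_B|D\varphi|\qquad\text{for all }\varphi\in\Lip_0(B).
\end{equation}

\subsection{Structural assumptions}\label{ass}
We assume that $F\in C^1(\Mat)\cap C^2(\Mat\setminus\{0\})$ and that, for some $\lambda,\Lambda>0$ and all $z\in\Mat$, $\varphi\in C_c^\infty(\R^n,\R^N)$,
\begin{gather}
\Lambda^{-1}|z|^p\le F(z)\le\Lambda(1+|z|^q),\qquad1<p\le q\le\q:=\frac{np}{n-1},\label{growth}\\
\int[F(z+D\varphi)-F(z)]\ge\lambda\int(|z|^2+|D\varphi|^2)^{\frac{p-2}2}|D\varphi|^2,\label{sqc}\\
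\partial^2F(z)-\partial^2(|z|^p/p)=o(|z|^{p-2})\qquad\text{as }z\to0.\label{origin}
\end{gather}
By approximation, \eqref{sqc} holds for $\varphi\in\Lip_0(B)$. In \cite{DF} the asymptotic condition is imposed on $\partial F$, together with a scale invariant modulus of continuity for $\partial^2F$. These two conditions imply \eqref{origin}, by the Arzel\`a--Ascoli theorem applied to $t^{2-p}\partial^2F(t\,\cdot)$ on an annulus.

Put $F_z(\xi):=F(z+\xi)-F(z)-\partial F(z)\cdot\xi$. We work with two kinds of pairs $(G,\Phi)$:
\begin{itemize}
\item[(D)] $G=F_0$ and $\Phi(t)=t^p$;
\item[(N)] $G(\xi)=|z|^{-p}F_z(|z|\xi)$ with $0<|z|\le M$, and $\Phi(t)=(1+t^2)^{p/2}-1$.
\end{itemize}
In both cases $\Phi$ is convex and doubling, and $\int_0^y\Phi(t)t^{-2}dt\le c\Phi(y)/y$. Set $\Psi(t):=\Phi(t)+(t-1)_+^{\q}$. In case (N), $\Phi(t)\approx\Psi(t)\approx t^2$ for $t\le1$, while $\Phi(t)\approx t^p$ and $\Psi(t)\approx t^{\q}$ for $t\ge1$.

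By \eqref{origin}, $|\partial^2F(\zeta)|\le c|\zeta|^{p-2}$ and $|\partial F_0(\zeta)|\le c|\zeta|^{p-1}$ on bounded sets. With \eqref{growth} this gives $-c|\zeta|^p\le F_0(\zeta)\le c(|\zeta|^p+|\zeta|^{\q})$ everywhere. Consequently, in both cases and uniformly in $z$,
\begin{equation}\label{G}
-c\,\Phi(|\xi|)\le G(\xi)\le c\,\Psi(|\xi|),\qquad\int\Phi(|D\varphi|)\le c\int G(D\varphi)\quad\text{for }\varphi\in\Lip_0(B).
\end{equation}
In case (N), \eqref{origin} also shows that the Hessians $\partial^2G$ are bounded and equicontinuous on $\{|\xi|\le1/2\}$, uniformly for $0<|z|\le M$. Hence
\begin{equation}\label{taylor}
G(\zeta+\xi)\le G(\zeta)+\partial G(\zeta)\cdot\xi+c\,\Psi(|\xi|)\qquad\text{for }|\zeta|\le1/4,\ \xi\in\Mat .
\end{equation}

\subsection{Almost minimizers}
The \emph{deficit} of $w\in\Lip(B)$, for an integrand $G$ and a datum $\mu$, is
\[
\df(w;B):=\sup_{\varphi\in\Lip_0(B)}\Big\{\int_B[G(Dw)-G(Dw+D\varphi)]+\langle\mu,\varphi\rangle\Big\}\ge0 .
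\]
It is unchanged if an affine function is added to $G$. For disjoint balls $B_i\subset B$ we have $\sum_i\df(w;B_i)\le\df(w;B)$.

\begin{lemma}\label{seq}
Let $u,U$ be as in Definition \ref{def} and let $B_*\Subset U$ be a ball. There are $u_j\in\Lip(B_*)$ with $u_j\rightharpoonup u$ in $W^{1,p}(B_*)$ and $\df(u_j;B_*)\to0$ for the integrand $F$.
\end{lemma}

\begin{proof}
Given $\eps\in(0,1)$, take $w_j\rightharpoonup u$ as in \eqref{relax} with $\lim\int_UF(Dw_j)\le\Fb(u;U)+\eps$. The integral is continuous on $W^{1,q}(U')$ for $U'\Subset U$, so by the Meyers--Serrin construction we may take $w_j\in C^\infty(U)$.

We claim that $\limsup\df(w_j;B_*)\le\eps$. Otherwise there are $\eps'>\eps$ and, along a subsequence, $\varphi_j\in\Lip_0(B_*)$ with
\[
\int_UF(Dw_j+D\varphi_j)-\langle\mu,\varphi_j\rangle\le\int_UF(Dw_j)-\eps'.
\]
By \eqref{growth}, the $\varphi_j$ are bounded in $W^{1,p}_0(B_*)$. A weak limit $\varphi$ satisfies $\Fb(u+\varphi;U)-\langle\mu,\varphi\rangle\le\Fb(u;U)+\eps-\eps'$, against minimality. Now let $\eps\to0$ and select a diagonal sequence, using \eqref{growth} and Rellich's theorem on $B_*$.
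\end{proof}

For such a sequence, or any subsequence of it, and for balls $B\subset B_*$, we write
\[
\Ex(z;B):=\limsup_j\Big(\fint_B|Du_j-z|^p\Big)^{1/p}.
\]

\subsection{An extension lemma}
Let $w\in\Lip(B_r)$, $0<h\le r/8$, $\sigma\in J:=(r/2,3r/4)$ and $d(y):={\rm dist}(y,\partial B_\sigma)$. Define
\[
\T_{\sigma,h}w(y):=\Big(1-\frac{d(y)}h\Big)\fint_{B_1(0)}w(y+d(y)\xi)\,d\xi\qquad\text{if }d(y)<h,
\]
and $\T_{\sigma,h}w:=0$ elsewhere. This map belongs to $\Lip_0(B_r)$ and equals $w$ on $\partial B_\sigma$.

\begin{lemma}\label{ext}
Let $\phi:=\T_{\sigma,h}w$, $g:=(|Dw|+|w|/h)\one_{B_r}$ and $\rho(x):=\sup_{0<\ell\le2h}\ell\,(g)_{B_\ell(x)}^{p/(n-1)}$. For all $\sigma\in J$ and $t>0$,
\begin{gather}
\int|D\phi|^{\q}\le c\int_{\partial B_\sigma}\rho\,(\mathcal Mg)^p\,d\mathcal H^{n-1},\label{e1}\\
\big|\{\sigma\in J:\partial B_\sigma\cap\{\rho>t\}\ne\emptyset\}\big|\le ct^{1-n}\int_{B_r}g^p.\label{e2}
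\end{gather}
Moreover, for all $\sigma\in J$ outside a set of measure at most $r/16$,
\begin{gather}
\fint_{B_r}|D\phi|\le c\frac hr\fint_{B_r}g,\qquad\fint_{B_r}|D\phi|^{\q}\le c\Big(\fint_{B_r}g^p\Big)^{\frac n{n-1}},\label{e3}\\
\fint_{B_r}\Psi(|D\phi|)\le c\frac hr\fint_{B_r}\Phi(g)+c\Big(\fint_{B_r}\Phi(g)\Big)^{\frac n{n-1}}.\label{e4}
\end{gather}
\end{lemma}

\begin{proof}
If $0<d(y)<h$ and $x\in\partial B_\sigma$ is nearest to $y$, then $|D\phi(y)|\le2(g)_{B_{d(y)}(y)}\le c_n(g)_{B_{2d(y)}(x)}$ with $c_n=2^{n+1}$. So, for every nondecreasing $\Theta$ with $\Theta(0)=0$,
\begin{equation}\label{e5}
\int\Theta(|D\phi|/c_n)\le c\int_{\partial B_\sigma}\int_0^{2h}\Theta\big((g)_{B_\ell(x)}\big)\,d\ell\,d\mathcal H^{n-1}(x).
\end{equation}
We have $(g)_{B_\ell(x)}^{\q}\le\min\{\mathcal Mg(x)^{\q},(\rho(x)/\ell)^n\}$. The integral of this minimum over $\ell>0$ is $\frac n{n-1}\rho(x)\mathcal Mg(x)^p$, which proves \eqref{e1}.

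Each $x$ with $\rho(x)>t$ is the center of a ball with $\ell t^{n-1}\le c\int_{B_\ell(x)}g^p$. By Vitali's lemma, $\{\rho>t\}$ is covered by balls whose radii add up to at most $ct^{1-n}\int g^p$. This proves \eqref{e2}. Take $t^{n-1}$ to be a large multiple of $r^{-1}\int g^p$. Then \eqref{e1}, \eqref{e2}, the maximal theorem and Chebyshev's inequality give the second bound in \eqref{e3}, outside a set of radii of measure $r/64$.

If $\Theta$ is convex, then by Jensen and Fubini the integral of \eqref{e5} over $\sigma\in J$ is at most $ch\int\Theta(g)$. Outside two more sets of measure $r/64$, this gives the first bound in \eqref{e3} and $\fint\Phi(|D\phi|)\le c(h/r)\fint\Phi(g)$.

Finally use \eqref{e5} with $\Theta(t)=(t-1)_+^{\q}$. Since $((g)_B-1)_+\le((g-1)_+)_B$, the proof of the second bound in \eqref{e3} applies to $(g-1)_+$. Outside a fourth set of measure $r/64$ it gives
\[
\fint(|D\phi|-c_n)_+^{\q}\le c\Big(\fint(g-1)_+^p\Big)^{\frac n{n-1}}.
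\]
As $(t-1)_+^p\le c\Phi(t)$ and $\Psi(t)\le c\Phi(t)+c(t-c_n)_+^{\q}$, we obtain \eqref{e4}.
\end{proof}

\subsection{Almost linear systems}
Fix $1<s<\min\{p,n/(n-1)\}$ and $Q:=\max\{2,\q\}$, and put
\[
E(v;B):=\min_{\xi}\Big(\fint_B|Dv-\xi|^s\Big)^{1/s}.
\]
Let $\A$ be a constant symmetric tensor with $|\A|\le L$ and $\int\A D\varphi\cdot D\varphi\ge L^{-1}\int|D\varphi|^2$ for $\varphi\in C^\infty_c$. We use two classical facts \cite[Chapter 10]{Gi}. First, on a ball, $-\dv(\A D\,\cdot)\colon W_0^{1,a}\to W^{-1,a}$ is an isomorphism for $1<a<\infty$, with scale invariant bounds depending on $n,N,L,a$. Second, $\A$-harmonic maps $y$ satisfy $E(y;B_{\tau r})\le c\tau E(y;B_r)$ for $\tau\le1/2$. Consider the system
\begin{equation}\label{lin}
-\dv\big(\A Dv+R(Dv)\big)=\mu\qquad\text{in }B=B_r(x).
\end{equation}

\begin{lemma}\label{linear}
There are $\omega_0,\tau\in(0,1/2)$ and $c$, depending on $n,N,p,L$, such that the following holds when $R\colon\Mat\to\Mat$ has Lipschitz constant at most $\omega_0$.
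\begin{itemize}
\item[(a)] If $R(0)=0$, $\kappa(B)<\infty$ and $\bar w\in W^{1,2}(B)$, then \eqref{lin} has a solution $v\in\bar w+W_0^{1,2}(B)$ with $\fint_B|Dv|^2\le c\fint_B|D\bar w|^2+c\kappa(B)^2$.
\item[(b)] If $\mathbb B$ is a measurable tensor field with $|\mathbb B|\le\omega_0$ and $Y\in L^Q(B)$, then $\dv((\A+\mathbb B)D\psi)=\dv Y$ has a solution $\psi\in W_0^{1,Q}(B)$ with $\|D\psi\|_{L^a}\le c\|Y\|_{L^a}$ for $a\in\{2,Q\}$.
\item[(c)] Every solution $v\in W^{1,2}(B)$ of \eqref{lin} satisfies
\begin{equation}\label{decay}
E(v;B_{\tau r})\le8^{-n-1}E(v;B_r)+c\,\theta(B_r).
\end{equation}
If $x$ is a Lebesgue point of $Dv$, then $|Dv(x)|\le c(\fint_B|Dv|^2)^{1/2}+c\,\I_1^\mu(x,2r)$.
\end{itemize}
\end{lemma}

\begin{proof}
For small $\omega_0$, (a) and (b) follow from the contraction principle, with \eqref{mz} used in (a). For (c), let $\xi$ realize $E(v;B_r)$ and let $y\in W_0^{1,s}(B_r)$ solve $-\dv\A Dy=\mu+\dv(R(Dv)-R(\xi))$. Since $s'>n$, Morrey's inequality gives
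\[
\Big(\fint_{B_r}|Dy|^s\Big)^{1/s}\le c\omega_0E(v;B_r)+c\theta(B_r).
\]
The map $v-y$ is $\A$-harmonic. Thus $E(v;B_{\tau r})\le c(\tau+\omega_0\tau^{-n})E(v;B_r)+c\tau^{-n}\theta(B_r)$. Choosing first $\tau$ and then $\omega_0$ gives \eqref{decay}. Summing \eqref{decay} over the radii $\tau^kr$ and using \eqref{sum}, we bound the sum of the differences of consecutive averages of $Dv$. This gives the last assertion.
\end{proof}

\section{Energy estimates}

In this section $(G,\Phi)$ is of type (D) or (N), and $w\in\Lip(B_r)$. We write
\[
e:=\Phi(|Dw|),\qquad\kappa:=\kappa(B_r),\qquad H(t;B):=\int_{B\cap\{|Dw|>t\}}e .
\]

\begin{lemma}\label{cacc}
For every $\eta>0$ there are $\eps_\eta\in(0,1)$ and $c_\eta$ such that, if $(e)_{B_r}\le\eps_\eta$, then
\[
(e)_{B_{r/2}}\le\eta(e)_{B_r}+c_\eta\Phi\big((|Dw|)_{B_r}\big)+c\kappa\,(|Dw|)_{B_r}+c\,\frac{\df(w;B_r)}{|B_r|}.
\]
\end{lemma}

\begin{proof}
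We may assume $(w)_{B_r}=0$. Let $\phi\in\Lip_0(B_r)$ equal $w$ on $\partial B_\sigma$. Apply the second inequality in \eqref{G} to the map that equals $w$ in $B_\sigma$ and $\phi$ outside. Test the deficit with $(\phi-w)\one_{B_\sigma}$. Together these give
\begin{equation}\label{basic}
c^{-1}\int_{B_\sigma}e\le\int_{B_r}G(D\phi)+|\langle\mu,(\phi-w)\one_{B_\sigma}\rangle|+\df(w;B_r).
\end{equation}
Take $\phi=\T_{\sigma,h}w$ with $h=\vartheta r$, $\vartheta\le1/8$, and $\sigma$ as in \eqref{e3}--\eqref{e4}. By \eqref{mz}, \eqref{e3} and Poincar\'e's inequality, the term with $\mu$ is at most $c\kappa\int_{B_r}|Dw|$.

Splitting the bound $|w(x)|\le c\int_{B_r}|Dw(y)||x-y|^{1-n}dy$ at $|x-y|=h$, we get
\[
\frac{|w(x)|}h\le c\int_{B_r\cap B_h(x)}\frac{|Dw(y)|}{h|x-y|^{n-1}}\,dy+c\vartheta^{-n}(|Dw|)_{B_r}.
\]
The kernel has mass at most $c(n)$. By Jensen's inequality,
\[
\fint_{B_r}\Phi(g)\le c(e)_{B_r}+c_\vartheta\Phi\big((|Dw|)_{B_r}\big)\le c_\vartheta(e)_{B_r}.
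\]
Hence \eqref{G} and \eqref{e4} give
\[
\fint_{B_r}G(D\phi)\le c\vartheta(e)_{B_r}+c_\vartheta\Phi\big((|Dw|)_{B_r}\big)+c_\vartheta(e)_{B_r}^{n/(n-1)}.
\]
Choose first $\vartheta$ and then $\eps_\eta$.
\end{proof}

\begin{lemma}\label{tail}
There are $\beta\in(0,1)$ and $c$ with the following property. Suppose that $0<t_0<t_1$, $\Phi(t_1)\le\eps_{1/2}$, $(e)_{B_r}<20^{-n}\Phi(t_0)$ and $\kappa\le\Phi(t_0)/t_0$. Then
\[
H(t_1;B_{r/2})\le\frac c{\log(t_1/t_0)}H(\beta t_0;B_r)+c\,\df(w;B_r).
\]
\end{lemma}

\begin{proof}
Let $t\in[t_0,t_1]$. For almost every $x\in B_{r/2}$ with $|Dw(x)|>t$ there is $\rr_x<r/20$ such that $(e)_{B_{\rr_x}(x)}=\Phi(t)$ and $(e)_{B_\rr(x)}\le\Phi(t)$ for $\rr_x\le\rr\le r/2$. By Vitali's lemma we can select balls $B_i$ of this family such that the $2B_i$ are disjoint and the $10B_i$ cover these points.

By Jensen's inequality $(|Dw|)_{2B_i}\le t$. Since $\Phi(t)/t$ is nondecreasing, Lemma \ref{cacc} on $2B_i$ with $\eta=1/2$ gives
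\[
\Phi(t)\le c\frac{\Phi(t)}t(|Dw|)_{2B_i}+c\,\frac{\df(w;2B_i)}{|B_i|}.
\]
For small $\beta$ the contribution of $\{|Dw|\le\beta t\}$ is absorbed on the left. Multiplying by $|B_i|$ and summing, we obtain
\[
H(t_1;B_{r/2})\le\sum_i\int_{10B_i}e\le c\sum_i\Phi(t)|B_i|\le c\frac{\Phi(t)}t\int_{B_r\cap\{|Dw|>\beta t\}}|Dw|+c\,\df(w;B_r).
\]
Now integrate over $(t_0,t_1)$ against $dt/t$, and use $\int_0^{y/\beta}\Phi(t)t^{-2}dt\le c\Phi(y)/y$.
\end{proof}

\section{The nondegenerate scenario}

Let $(G,\Phi)$ be of type (N) and $\A:=\partial^2G(0)$. By \eqref{G}, Lemma \ref{linear} applies with $L$ independent of $z$. Fix $\delta_0\le1/4$ such that $|\partial^2G-\A|\le\omega_0$ on $\{|\xi|\le\delta_0\}$. Let $\Pi$ be the nearest point projection onto this ball, and put
\[
R:=(\partial G-\A)\circ\Pi,\qquad\mathcal A:=\A+R.
\]
Then $R(0)=0$, $\Lip R\le\omega_0$, and $\mathcal A=\partial G$ on $\{|\xi|\le\delta_0\}$.

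We use Lipschitz truncation in the form of \cite[Proposition A.1]{FJM}. There is $c_*=c_*(n,N)\ge1$ such that, for every ball $B$, $w\in W^{1,1}(B)$ and $\delta>0$, some $\bar w\in\Lip(B)$ satisfies
\[
|D\bar w|\le c_*\delta,\qquad|\{w\ne\bar w\}|\le\frac{c_*}\delta\int_{B\cap\{|Dw|>\delta\}}|Dw|.
\]
We fix $\delta:=\delta_0/c_*$. The point of the next lemma is that its right-hand side contains no term in $\theta$ or $\kappa$.

\begin{lemma}\label{comp}
For every $\eta>0$ there are $\delta',\eps\in(0,1)$ with the following property. If $w\in\Lip(B_r)$ and $(e)_{B_r}+\kappa(B_r)\le\eps$, then there is a solution $v\in W^{1,2}(B_{r/4})$ of $-\dv\mathcal A(Dv)=\mu$ such that
\[
H(\delta';B_{r/8})+\int_{B_{r/8}}\Phi(|Dw-Dv|)\le\eta H(\delta';B_r)+c\,\df(w;B_r).
\]
\end{lemma}

\begin{proof}
The constants $c$ below do not depend on $\eta,\delta',\eps$. We choose $\delta'$ at the end, and then $\eps$. Write $H:=H(\delta;B_{r/2})$ and $\df:=\df(w;B_r)$.

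\emph{Step 1: truncation.} Let $\bar w$ be the truncation of $w$ on $B_{r/2}$, and $b:=w-\bar w$. Then $|D\bar w|\le\delta_0$ and
\begin{equation}\label{bad}
\int_{\{b\ne0\}}(1+|Dw|^p)\le cH\le c\eps|B_r|.
\end{equation}
For small $\eps$, the map $b$ vanishes on half of $B_{r/2}$. By Poincar\'e's inequality, $g:=|Db|+16|b|/r$ satisfies $\int_{B_{r/2}}(g+g^p)\le cH$. Apply \eqref{e3} on $B_{r/2}$ with $h=r/16$. We find $\sigma\in(r/4,3r/8)$ such that $\phi:=\T_{\sigma,h}b$ satisfies
\begin{equation}\label{phi}
\int\big(|D\phi|+|D\phi|^{\q}\big)\le cH.
\end{equation}

\emph{Step 2: the residual.} Let $\varphi\in\Lip_0(B_{r/4})$. Test the deficit with $(\phi-b)\one_{B_\sigma}+\varphi$. By \eqref{mz}, \eqref{bad} and \eqref{phi}, $|\langle\mu,(\phi-b)\one_{B_\sigma}\rangle|\le cH$. Therefore
\[
\int_{B_\sigma}G(Dw)\le\int_{B_\sigma}G(D\bar w+D\phi+D\varphi)-\langle\mu,\varphi\rangle+cH+\df.
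\]
By \eqref{G} and \eqref{bad}, the left-hand side is at least $\int_{B_\sigma}G(D\bar w)-cH$. On the right we use \eqref{taylor} at $\zeta=D\bar w$, the bound $\Psi(t_1+t_2)\le c(t_1+t_1^{\q}+t_2^2+t_2^Q)$, and \eqref{phi}. The result is
\begin{equation}\label{res}
\langle\mu,\varphi\rangle-\int\mathcal A(D\bar w)\cdot D\varphi\le c\int\big(|D\varphi|^2+|D\varphi|^Q\big)+cH+\df.
\end{equation}
By density, \eqref{res} holds for all $\varphi\in W_0^{1,Q}(B_{r/4})$.

\emph{Step 3: duality.} Let $v\in\bar w+W_0^{1,2}(B_{r/4})$ be given by Lemma \ref{linear}(a). By \eqref{bad}, $\fint_{B_{r/4}}|D\bar w|^2\le c\eps$. Parts (a) and (c) of that lemma give
\begin{equation}\label{vsmall}
\|Dv\|_{L^\infty(B_{r/8})}\le c\sqrt\eps\le\delta'/2,
\end{equation}
if $\eps$ is small in terms of $\delta'$. Put $y:=\bar w-v$ and $X:=\int_{B_{r/8}}|Dy|^2$. Note that $|Dy|\le1$ in $B_{r/8}$.

We can write $\mathcal A(D\bar w)-\mathcal A(Dv)=(\A+\mathbb B)Dy$ with a measurable field $|\mathbb B|\le\omega_0$. Let $\psi\in W_0^{1,Q}(B_{r/4})$ solve $\dv((\A+\mathbb B^T)D\psi)=\dv(\one_{B_{r/8}}Dy)$, as in Lemma \ref{linear}(b). Then
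\[
\int\big(|D\psi|^2+|D\psi|^Q\big)\le cX,\qquad\int\mathcal A(D\bar w)\cdot D\psi-\langle\mu,\psi\rangle=\int(\A+\mathbb B)Dy\cdot D\psi=X.
\]
Taking $\varphi=-t\psi$ in \eqref{res}, with $0<t\le1$, gives $tX\le ct^2X+cH+\df$. A fixed small $t$ yields $X\le c(H+\df)$. By \eqref{vsmall}, $|Dw|\le2|Dw-Dv|$ on $B_{r/8}\cap\{|Dw|>\delta'\}$. With \eqref{bad} we conclude that
\[
H(\delta';B_{r/8})+\int_{B_{r/8}}\Phi(|Dw-Dv|)\le c\int_{B_{r/8}}\Phi(|Db|)+cX\le c(H+\df).
\]

\emph{Step 4: choice of the parameters.} Fix $t_1\le\delta$ with $\Phi(t_1)\le\eps_{1/2}$. For $t_0<t_1$ put $\delta':=\beta t_0$. If $\eps$ is small in terms of $t_0$, Lemma \ref{tail} gives
\[
H\le H(t_1;B_{r/2})\le\frac c{\log(t_1/t_0)}H(\delta';B_r)+c\,\df.
\]
It remains to take $t_0$ small in terms of $\eta$.
\end{proof}

We now return to the sequence $(u_j)$ of Lemma \ref{seq}.

\begin{proposition}\label{nondeg}
For every $M>0$ there is $\eps^*_M\in(0,1)$ with the following property. If $B_r\Subset B_*\cap\Omega^\mu$, $0<|z|\le M$, $\Ex(z;B_r)\le\eps^*_M|z|$ and $\kappa(B_r)\le\eps^*_M|z|^{p-1}$, then $u\in C^1(B_{r/2})$ and $|Du-z|\le|z|$ in $B_{r/2}$.
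\end{proposition}

\begin{proof}
The maps $w_j:=(u_j-zx)/|z|$ converge weakly to $w:=(u-zx)/|z|$. Their deficits tend to zero for the integrand (N) and the datum $|z|^{1-p}\mu$. In this proof $\theta$, $\kappa=\kappa(B_r)$ and $\I_1$ refer to that datum.

Take $\delta',\eps$ from Lemma \ref{comp} with $\eta=\frac14(\tau/8)^n$. Fix $x\in B_{r/2}$, and set $r_k:=(\tau/8)^kr/2$ and $B_k:=B_{r_k}(x)$. Define $a_k:=(Dw)_{B_k}$ and
\begin{gather*}
e_k:=\limsup_j\fint_{B_k}\Phi(|Dw_j|),\qquad E_k:=\limsup_jE(w_j;B_k),\\
T_k^2:=\limsup_j\fint_{B_k}\Phi(|Dw_j|)\one_{\{|Dw_j|>\delta'\}}.
\end{gather*}
Since $s\le\min\{2,p\}$, we have $(\fint|\xi|^s)^{1/s}\le c(\fint\Phi(|\xi|))^{1/2}$ whenever $\fint\Phi(|\xi|)\le1$. So, given $\eps_0\in(0,1)$, we can choose $\eps^*_M$ such that
\[
e_0^{1/2}+T_0+E_0+|a_0|+\kappa\le\eps_0.
\]

There is a fixed $\hat\eps>0$ such that, if $e_k+\kappa<\hat\eps$, then
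\begin{equation}\label{rec}
\begin{aligned}
T_{k+1}&\le\tfrac12T_k,&E_{k+1}&\le\tfrac12E_k+c\theta(B_k)+cT_k,\\
|a_{k+1}-a_k|&\le cE_k,&e_{k+1}&\le\tfrac12e_k+c(|a_k|+E_k)^2+c\kappa^2.
\end{aligned}
\end{equation}
Indeed, Lemma \ref{comp} applies to $w_j$ on $B_k$ for large $j$, and gives the bound for $T_{k+1}$. It also gives solutions $v_j$ with $\limsup_j(\fint_{\frac18B_k}|Dw_j-Dv_j|^s)^{1/s}\le cT_k$. Applying \eqref{decay} to $v_j$ on $\frac18B_k$, and using $E(w_j;\frac18B_k)\le8^nE(w_j;B_k)$, we get the bound for $E_{k+1}$. The bound for the averages follows from weak convergence. The bound for $e_{k+1}$ is Lemma \ref{cacc} with $\eta=\frac12(\tau/4)^n$, because $\limsup_j(|Dw_j|)_{B_k}\le|a_k|+2E_k$.

Suppose \eqref{rec} holds for the indices $0,\dots,k$. Summing and using \eqref{sum}, we find $\sum_{i\le k+1}(T_i+E_i)\le c\eps_0$. Hence $|a_i|\le c\eps_0$ and $e_i\le c\eps_0^2$ for $i\le k+1$, with $c$ independent of $k$. If $\eps_0$ is small, then $e_{k+1}+\kappa<\hat\eps$. By induction \eqref{rec} holds for all $k$, and $|a_k|\le1$.

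Since $B_r\Subset\Omega^\mu$, we have $\theta(B_k)\to0$ uniformly in $x$. So $E_k\to0$ uniformly in $x$, and
\[
\sum_{i\ge k}|a_{i+1}-a_i|\le c\sum_{i\ge k}E_i\le c\big(E_k+\I_1(x,2r_k)+2^{-k}\big)\to0
\]
uniformly in $x\in B_{r/2}$. The continuous functions $x\mapsto(Dw)_{B_{r_k}(x)}$ thus converge uniformly. Their limit is a continuous representative of $Dw$, bounded by one.
\end{proof}

\section{The degenerate scenario}\label{degsec}

\begin{lemma}\label{deg}
There is $C_0\ge1$ such that for every $\eta>0$ there are $\tau_0\in(0,1/8)$ and $\eps>0$ with the following property. If $B_r\subset B_*$, $0<t\le\eps$, $\Ex(0;B_r)\le t$ and $\kappa(B_r)\le\eps t^{p-1}$, then $z:=(Du)_{B_{\tau_0r}}$ satisfies $|z|\le C_0t$ and $\Ex(z;B_{\tau_0r})\le\eta t$.
\end{lemma}

\begin{proof}
By \cite{Uh,AF}, maps $v$ that are $p$-harmonic in $B_{1/4}$ and satisfy $\fint_{B_1}|Dv|^p\le2$ have gradients uniformly bounded in $C^{0,\alpha}(B_{1/8})$, for some $\alpha>0$. Choose $C_0$ and $\tau_0$ such that all these maps have $|Dv|\le C_0/2$ and ${\rm osc}\,Dv\le\eta/2$ on $B_{\tau_0}$.

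Suppose that no $\eps$ works. For $\eps=1/k$, take a counterexample with level $t_k$, pick a suitable large index $j$, and rescale $u_j$ to $B_1$, dividing its gradient by $t_k$. We obtain $w_k\in\Lip(B_1)$ with zero mean and $\fint_{B_1}|Dw_k|^p\le2$ such that, for each $k$,
\begin{equation}\label{contra}
|(Dw_k)_{B_{\tau_0}}|>C_0\qquad\text{or}\qquad\fint_{B_{\tau_0}}|Dw_k-(Dw_k)_{B_{\tau_0}}|^p>\eta^p.
\end{equation}
Their deficits tend to zero for the integrands $G_k:=t_k^{-p}F_0(t_k\,\cdot)$ and for data with $\kappa(B_1)\le1/k$. By \eqref{origin}, $G_k(\xi)\to|\xi|^p/p$ locally uniformly, and
\[
-c|\xi|^p\le G_k(\xi)\le c\big(|\xi|^p+t_k^{\q-p}|\xi|^{\q}\big).
\]
We may assume $w_k\rightharpoonup v$ in $W^{1,p}(B_1)$.

Fix $c_1$ with $c_1^p>2\cdot20^n$. Apply Lemma \ref{tail} in case (D), before rescaling, with the levels $c_1t_k$ and $Kt_k$, where $K>c_1$. This gives
\begin{equation}\label{equi}
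\limsup_k\int_{B_{1/2}\cap\{|Dw_k|>K\}}|Dw_k|^p\le\frac c{\log(K/c_1)}.
\end{equation}

Choose Lipschitz maps $v_k\to v$ in $W^{1,p}(B_1)$, so slowly that $t_k^{\q-p}\int|Dv_k|^{\q}\to0$. Put $h_k:=\|w_k-v_k\|_{L^p}+1/k\to0$. By \eqref{e3} on $B_{1/2}$, there are $\sigma_k\in(1/4,3/8)$ such that the gradients of $\phi_k:=\T_{\sigma_k,h_k}(w_k-v_k)$ are bounded in $L^{\q}$ and tend to zero in $L^1$, hence in $L^p$. We may assume $\sigma_k\to\sigma$.

For $\psi\in C_c^\infty(B_{1/4})$, compare $w_k$ with $v_k+\phi_k+\psi$ in $B_{\sigma_k}$. We use \eqref{equi}, then \eqref{mz}, and then Vitali's convergence theorem:
\begin{align*}
\frac1p\int_{B_{\sigma_k}}|Dw_k|^p&\le\int_{B_{\sigma_k}}G_k(Dw_k)+o(1)\\
&\le\int_{B_{\sigma_k}}G_k(Dv_k+D\phi_k+D\psi)+o(1)=\frac1p\int_{B_\sigma}|Dv+D\psi|^p+o(1).
\end{align*}
Since $\one_{B_{\sigma_k}}Dw_k\rightharpoonup\one_{B_\sigma}Dv$ in $L^p$, the map $v$ is $p$-harmonic in $B_{1/4}$. The choice $\psi=0$ shows that $Dw_k\to Dv$ strongly in $L^p(B_{1/4})$. This contradicts \eqref{contra}.
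\end{proof}

\begin{proposition}\label{epsreg}
For every $M>0$ there is $\eps>0$ with the following property. If $B_r\Subset B_*\cap\Omega^\mu$, $|z|\le M$ and $\Ex(z;B_r)+\kappa(B_r)\le\eps$, then $u\in C^1(B_{r/2})$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{deg} with $\eta=\eps_1^*/4$ and call the resulting threshold $\eps_d$. Decrease it so that $C_0\eps_d\le1$ and $\eps_d\le4^{1-p}\eps_1^*$. For $0<t\le\eps_d$, call a ball $B\Subset B_*\cap\Omega^\mu$ \emph{$t$-good} if $\Ex(0;B)\le t$ and $\kappa(B)\le\eps_dt^{p-1}$.

Let $B_\rr(x)$ be $t$-good and $z':=(Du)_{B_{\tau_0\rr}(x)}$. There are two alternatives.
\begin{itemize}
\item If $|z'|\ge t/4$, Proposition \ref{nondeg} applies on $B_{\tau_0\rr}(x)$. So $u$ is $C^1$ near $x$, and $|Du(x)|\le2C_0t$.
\item If $|z'|<t/4$, then $\Ex(0;B_{\tau_0\rr}(x))\le t/2$. So $B_{\tau_0\rr}(x)$ is $t'$-good, where
\[
t':=\max\big\{t/2,\ (\kappa(B_{\tau_0\rr}(x))/\eps_d)^{1/(p-1)}\big\}\le t.
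\]
\end{itemize}
We iterate. If the second alternative always occurs, the levels tend to zero, because $x\in\Omega^\mu$. Then $\Ex(0;B_{\rr_k}(x))\to0$ for $\rr_k=\tau_0^k\rr$, so $x$ is a Lebesgue point with $Du(x)=0$. Thus the center of a $t$-good ball is always a Lebesgue point with $|Du(x)|\le2C_0t$.

The precise representative of $Du$ is also continuous at $x$. This is clear if the first alternative occurs at some step. Otherwise, given $t''\le\eps_d$, for large $k$ all the balls $B_{\rr_k/2}(y)$ with $y\in B_{\rr_k/2}(x)$ are $t''$-good. Hence $|Du(y)|\le2C_0t''$ for these $y$.

Now let $\eps$ be small. If $|z|\le2^{-n-1}\eps_d$, all the balls $B_{r/2}(x)$ with $x\in B_{r/2}$ are $\eps_d$-good. If $|z|>2^{-n-1}\eps_d$, Proposition \ref{nondeg} applies directly.
\end{proof}

\section{Partial gradient continuity}

It remains to verify the smallness of $\Ex$, which refers to the sequence $(u_j)$ and not only to $u$. Put
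\[
\kappa_p(B):=\sup\Big\{\frac{|\langle\mu,\varphi\rangle|}{|B|}:\ \varphi\in\Lip_0(B),\ \fint_B|D\varphi|^p\le1\Big\}.
\]
By \eqref{mz}, $\kappa_p\le c\kappa$. Also, $\mu$ is locally the divergence of an $L^{p'}$ field. Therefore $\kappa_p(B_r(x))\to0$ as $r\to0$ for almost every $x\in\Omega$, with no assumption on the potential.

\begin{lemma}\label{entry}
{\rm(a)} Let $q<\q$. For all $M,\eps>0$ there is $\eps'>0$ such that, if $B_r\subset B_*$, $|z|\le M$ and $\fint_{B_r}|Du-z|^p+\kappa_p(B_r)\le\eps'$, then $\liminf_j\fint_{B_{r/2}}|Du_j-z|^p\le\eps$.

{\rm(b)} Let $q\le\q$. For almost every $x_0\in B_*$,
\[
\liminf_{r\to0}\ \liminf_j\fint_{B_r(x_0)}|Du_j-Du(x_0)|^p=0.
\]
\end{lemma}

\begin{proof}
Take Lipschitz maps $v_j\to u$ in $W^{1,p}(B_*)$, and put $h_j:=\|u_j-v_j\|_{L^p(B_*)}+1/j\to0$. The functions $g_j:=(|Du_j-Dv_j|+|u_j-v_j|/h_j)\one_{B_*}$ are bounded in $L^p$.

Given $B_r\subset B_*$ and $|z|\le M$, let $a$ be the affine map with $Da=z$ and $(a)_{B_r}=(u)_{B_r}$. For large $j$ and a radius $\sigma_j\in J$ to be chosen, set
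\[
\phi_j':=\T_{\sigma_j,h_j}(u_j-v_j),\qquad\phi_j'':=\T_{\sigma_j,r/8}(v_j-a),\qquad\phi_j:=\phi_j'+\phi_j''.
\]
Then $\phi_j=u_j-a$ on $\partial B_{\sigma_j}$. By \eqref{e3} and Poincar\'e's inequality, for $\sigma_j$ outside a set of measure $r/16$,
\begin{equation}\label{second}
\Big(\fint_{B_r}|D\phi_j''|^{\q}\Big)^{1/\q}\le c\Big(\fint_{B_r}|Du-z|^p\Big)^{1/p}+o(1).
\end{equation}
We repeat the derivation of \eqref{basic} for $u_j-a$ and $F_z$, using \eqref{sqc}. We have $F_z(\xi)\le c(|\xi|+|\xi|^q)$, and $|\xi|^p\le\eta+c_\eta(|z|^2+|\xi|^2)^{(p-2)/2}|\xi|^2$ for every $\eta>0$. Put
\[
X_j:=\frac1{|B_r|}\int_{B_{\sigma_j}}|Du_j-z|^p,\qquad N_j:=\Big(\fint_{B_r}|D\phi_j|^q\Big)^{1/q}.
\]
We obtain $X_j\le\eta+c_\eta[N_j+N_j^q+\kappa_p(B_r)(X_j^{1/p}+N_j)]+o(1)$. By Young's inequality,
\begin{equation}\label{X}
2^{-n}\fint_{B_{r/2}}|Du_j-z|^p\le X_j\le2\eta+c_\eta\big[N_j+N_j^q+\kappa_p(B_r)^{p'}\big]+o(1).
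\end{equation}
In view of \eqref{second}, we only have to make $\fint_{B_r}|D\phi_j'|^q$ small.

(a) By \eqref{e3}, outside another set of radii of measure $r/16$, the gradients $D\phi_j'$ are bounded in $L^{\q}$ and tend to zero in $L^1$. Hence they tend to zero in $L^q$.

(b) Pass to a subsequence with $g_j^p\,dx\overset*\rightharpoonup\pi$. For almost every $x_0$ we have $\pi(\bar B_r(x_0))\le C(x_0)r^n$ for all $r$. Let $\rho_j$ be the function $\rho$ of Lemma \ref{ext} formed with $g_j$ and $h_j$. For $K\in\mathbb N$ put
\[
Y_{j,K}(x_0,r):=r^{-n-1}\int_{B_r(x_0)\cap\{\rho_j\le Kr\}}\rho_j\,(\mathcal Mg_j)^p.
\]
By Fubini's theorem and the maximal theorem,
\[
\int_{\R^n}\int_0^\infty Y_{j,K}(x_0,r)\,\frac{dr}r\,dx_0\le|B_1|K\int(\mathcal Mg_j)^p\le CK,
\]
with $C$ independent of $j$. By Fatou's lemma, $\int_0^\infty\liminf_jY_{j,K}(x_0,r)\,dr/r$ is finite for almost every $x_0$ and all $K$. For such $x_0$,
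\begin{equation}\label{Y}
\liminf_{r\to0}\ \liminf_jY_{j,K}(x_0,r)=0.
\end{equation}
Take $x_0$ with these properties such that, in addition, $\kappa_p(B_r(x_0))\to0$ and $\fint_{B_r(x_0)}|Du-z|^p\to0$ for $z=Du(x_0)$.

By \eqref{e2}, for large $j$ the radii $\sigma\in J$ whose sphere meets $\{\rho_j>Kr\}$ have measure at most $cK^{1-n}C(x_0)r$. Fix $K$ so that this is at most $r/16$. Discard these radii, and one more set of measure $r/16$ by Chebyshev's inequality. For the remaining radii \eqref{e1} gives
\[
\fint_{B_r}|D\phi_j'|^{\q}\le cY_{j,K}(x_0,r).
\]
We have discarded three sets of measure $r/16$, while $|J|=r/4$, so an admissible $\sigma_j$ exists. Now \eqref{second}, \eqref{X} and \eqref{Y} give the assertion, as $\eta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Cover $\Omega$ by countably many balls $B_*$ as in Lemma \ref{seq}. At almost every $x_0\in B_*\cap\Omega^\mu$, Lemma \ref{entry}(b) provides a small ball and a subsequence to which Proposition \ref{epsreg} applies with $z=Du(x_0)$. Hence $x_0\in\Omega_u$.

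For the last statement, choose $B\Subset B_*\Subset U$. Apply Lemma \ref{entry}(a) with $z=(Du)_B$, pass to a subsequence, and use Proposition \ref{epsreg} on $B_{r/2}(x_0)$.
\end{proof}

\begin{remark}
Theorem \ref{t1} also holds for nondegenerate integrands. Suppose that $F\in C^2(\Mat)$ satisfies \eqref{growth}, and \eqref{sqc} with $1+|z|^2$ in place of $|z|^2$. Then \eqref{origin} is not needed. One takes $G=F_z$ in (N) for all $|z|\le M$, uses $w_j=u_j-zx$ in Proposition \ref{nondeg}, and omits Section \ref{degsec}.
\end{remark}

\section{Necessity of the potential condition}

We prove Theorem \ref{t2}. If $|\mu|\le\nu$, then $\mu\in W^{-1,p'}(\Omega)$ and $\Omega^\nu\subset\Omega^\mu$. So (i) implies (ii) by Theorem \ref{t1}. From now on assume that $S:=\Omega\setminus\Omega^\nu$ has positive measure. In this section $\Phi$ and $\Psi$ are those of case (N).

\subsection{A region of convexity}
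Since $F\ge0=F(0)$, we have $\partial F(0)=0$. For all small $z\ne0$ and all $\xi$,
\begin{equation}\label{support}
F_z(\xi)\ge c^{-1}(|z|+|\xi|)^{p-2}|\xi|^2.
\end{equation}
Indeed, by \eqref{origin} there is $t_2>0$ with $\partial^2F(\zeta)\ge c^{-1}|\zeta|^{p-2}{\rm Id}$ for $0<|\zeta|\le t_2$. This gives \eqref{support} when $|z|,|z+\xi|\le t_2$. If $|z+\xi|>t_2$ and $|z|$ is much smaller than $t_2$, then $\Lambda^{-1}|z+\xi|^p$ dominates $F(z)+|\partial F(z)||\xi|\le c(|z|^p+|z|^{p-1}|\xi|)$.

Let $\A_0$ be the Hessian of $|z|^p/p$ at $e_1\otimes e_1$, that is, $\A_0\xi=\xi+(p-2)\xi_{11}\,e_1\otimes e_1$. Let $\omega_0,\tau$ be given by Lemma \ref{linear} for $\A_0$. A number $\omega=\omega(n,N,p)\le\omega_0$ will be fixed below. By \eqref{origin}, we can choose $z_0=t\,e_1\otimes e_1$ with $t>0$ small, and a small closed ball $Z\not\ni0$ centered at $z_0$, such that \eqref{support} and $|t^{2-p}\partial^2F-\A_0|\le\omega$ hold on $Z$. In particular $F_z(\xi)\ge c^{-1}\Phi(|\xi|)$ for $z\in Z$.

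\subsection{Data without $C^1$ solutions}
Let $P$ be the set of $x\in\Omega$ with
\[
\lim_{r\to0}\ \sup_{y\in B_r(x)}\I_1^\nu(y,r)>0.
\]
Then $P\subset S$. By compactness, every open subset of $\Omega$ that misses $P$ lies in $\Omega^\nu$. So $P$ is dense in $S$. For $\alpha\in(0,1]$, let $X_\alpha:=\{f\in L^1(\nu;\R^N):|f|\le\alpha\}$, a complete metric space.

\begin{lemma}\label{baire}
Let $\omega=\omega(n,N,p)$ be small enough, and let $x\in P$. Call $f\in X_\alpha$ solvable at $x$ if $-\dv\partial F(Dv)=f\nu$ has, in some neighborhood of $x$, a $C^1$ solution with gradient in $Z$. Then the solvable $f$ form a meagre subset of $X_\alpha$.
\end{lemma}

\begin{proof}
The divergence of a bounded field has no atoms. So if $\nu(\{x\})>0$, solvability forces $f(x)=0$, and the claim follows. Let $\nu(\{x\})=0$. We construct $\gamma>0$ and maps $\varphi_k\in C_c^\infty$, with supports shrinking to $x$, such that
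\begin{equation}\label{test}
\int|\varphi_k|\,d\nu\ge\gamma,\qquad\limsup_k\Big|\int\varphi_k\cdot f\,d\nu\Big|\le\frac{\alpha\gamma}4\quad\text{for every solvable }f.
\end{equation}
This suffices. Indeed, the sets $O_l:=\bigcup_{k\ge l}\{f:\int\varphi_k\cdot f\,d\nu>\alpha\gamma/2\}$ are open. They are dense, because replacing $f$ by $\alpha\varphi_k/|\varphi_k|$ on $\{\varphi_k\ne0\}$ is a small change in $L^1(\nu)$ for large $k$. No solvable $f$ lies in $\bigcap_lO_l$.

Write $\theta_\nu(B_r):=r^{1-n}\nu(B_r)$. Below, $f$ is solvable and $v$ is a corresponding solution.

\emph{Case 1: there are $y_k\to x$ and $r_k\to0$ with $\theta_\nu(B_{r_k}(y_k))\ge\gamma>0$.} Take $\varphi_k:=r_k^{1-n}\chi((\cdot-y_k)/r_k)e_1$, where $\chi\in C_c^\infty$ equals one on $B_1$. Then $\|D\varphi_k\|_{L^1}\le c$, and so
\[
\int\varphi_k\cdot f\,d\nu=\int[\partial F(Dv)-\partial F(Dv(x))]\cdot D\varphi_k\to0.
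\]

\emph{Case 2: $\theta_\nu(B_r(y))\to0$ as $(y,r)\to(x,0)$.} We have $\I_1^\nu(y,r)\le c\sum_{i\ge0}\theta_\nu(B_{\tau^ir}(y))$. Since $x\in P$, there are $\gamma_0>0$, $y_k\to x$ and $r_k\to0$ such that $\sum_i\theta_{k,i}>\gamma_0$, where $B_{k,i}:=B_{\tau^ir_k}(y_k)$ and $\theta_{k,i}:=\theta_\nu(B_{k,i})$. As $\sup_i\theta_{k,i}\to0$, we can choose integers $I_k$ with
\[
\sum_{i=0}^{I_k}\theta_{k,i}\to\gamma_0 .
\]
Let $\chi_{k,i}\in C_c^\infty(B_{k,i})$ be rescaled copies of one cutoff function, with values in $[0,1]$ and equal to one on $B_{k,i+1}$. Put $\zeta_{k,i}:=\chi_{k,i}-\chi_{k,i+1}\ge0$ and $\zeta_k:=\sum_{i=0}^{I_k}\zeta_{k,i}$. Then $\zeta_k=1$ on $B_{k,1}\setminus B_{k,I_k+1}$, and so
\[
\int\zeta_k(y)|y-y_k|^{1-n}\,d\nu(y)\ge\sum_{i=1}^{I_k}(\theta_{k,i}-\tau^{n-1}\theta_{k,i+1})\ge\frac{\gamma_0}2-o(1).
\]
Let $\Gamma$ be the fundamental solution of the scalar operator $\Delta+(p-2)\partial_1^2$. Then $|D\Gamma(y)|\approx|y|^{1-n}$. Hence, for large $k$, there is an index $l=l(k)$ such that
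\[
K_k:=\partial_l\Gamma(\cdot-y_k)\,e_1,\qquad\varphi_k:=\zeta_kK_k
\]
satisfy $\int|\varphi_k|\,d\nu\ge\gamma:=\gamma_0/c(n,p)$. Note that $K_k$ is $\A_0$-harmonic away from $y_k$.

Let $R$ be the composition of $t^{2-p}\partial F-\A_0$ with the projection onto $Z$. Then $\Lip R\le\omega$, and $v$ solves \eqref{lin} with datum $t^{2-p}f\nu$. Thus, for large $k$,
\begin{equation}\label{split}
t^{2-p}\int\varphi_k\cdot f\,d\nu=\int\A_0Dv\cdot D\varphi_k+\sum_{i=0}^{I_k}\int R(Dv)\cdot D(\zeta_{k,i}K_k).
\end{equation}
Let $a_k$ be the first order Taylor polynomial of $v$ at $y_k$. The first term on the right equals $-\int(v-a_k)\cdot\dv(\A_0D\varphi_k)$. The divergence is supported in $B_{k,0}\setminus B_{k,1}$ and $B_{k,I_k+1}\setminus B_{k,I_k+2}$, where it is bounded by $c|y-y_k|^{-n-1}$. Since $v\in C^1$, this term tends to zero.

In each term of the sum we may subtract a constant from $R(Dv)$, and $|D(\zeta_{k,i}K_k)|\le c/|B_{k,i}|$. By \eqref{decay}, the sum is bounded in absolute value by
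\[
c\omega\sum_{i=0}^{I_k}E(v;B_{k,i})\le c\omega\Big(E(v;B_{k,0})+\alpha t^{2-p}\sum_{i=0}^{I_k}\theta_{k,i}\Big),
\]
with $c=c(n,N,p)$. Since $E(v;B_{k,0})\to0$, \eqref{split} gives $\limsup_k|\int\varphi_k\cdot f\,d\nu|\le c\omega\alpha\gamma_0$. This is \eqref{test} if $\omega=\omega(n,N,p)$ is small.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}
\emph{Step 1: the minimizer.} Let $P_0$ be a countable dense subset of $P$. By Lemma \ref{baire} and Baire's theorem, some $f\in X_\alpha$ is not solvable at any point of $P_0$. Put $\mu:=f\nu$ and $a(x):=z_0x$.

The functional $\Fb(\cdot\,;\Omega)$ is sequentially weakly lower semicontinuous on $W^{1,p}(\Omega)$, by \eqref{growth} and a diagonal argument. By \eqref{support} and the convexity of $\Phi$,
\[
\Fb(w;\Omega)\ge F(z_0)|\Omega|+c^{-1}\int_\Omega\Phi(|Dw-z_0|)\qquad\text{for }w\in a+W_0^{1,p}(\Omega).
\]
Hence $\Fb(w;\Omega)-\langle\mu,w-a\rangle$ has a minimizer $u$ in this class. It satisfies Definition \ref{def} with $U=\Omega$. Comparison with $a$ gives
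\[
\int_\Omega\Phi(|Du-z_0|)\le c\alpha\|\nu\|_{W^{-1,p'}}\|Du-z_0\|_{L^p}.
\]
As $p>1$, the left-hand side is $O(\alpha)$, uniformly in $f$. So for small $\alpha$ the set
\[
S':=\{x\in S:Du(x)\in{\rm int}\,Z\}
\]
has positive measure. We show that $|S'\cap\Omega_u|=0$, which disproves (ii).

\emph{Step 2: the Euler--Lagrange system.} Suppose that $|S'\cap\Omega_u|>0$. Take $B_*$, $(u_j)$ and a point $x_0\in S'\cap\Omega_u\cap B_*$ at which Lemma \ref{entry}(b) holds. Let $B'\Subset B_*\cap\Omega_u$ be a ball around $x_0$ in which $Du\in Z$. For a subsequence of $(u_j)$ and balls $B\subset B'$, set
\[
\bar e(B):=\limsup_j\fint_B\Phi(|Du_j-Du|).
\]
Let $B_r\subset B'$ be any ball and $\psi\in C_c^\infty(B_{r/4})$. Put $h_j:=\|u_j-u\|_{L^p}^{1/2}+1/j$ and $\phi_j:=\T_{\sigma_j,h_j}(u_j-u)$, with $\sigma_j$ as in \eqref{e3}--\eqref{e4}. Then
\[
D\phi_j\to0\ \text{ in }L^p,\qquad\limsup_j\fint_{B_r}\Psi(|D\phi_j|)\le c\,\bar e(B_r)^{\frac n{n-1}}.
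\]
Moreover $(u+\phi_j-u_j)\one_{B_{\sigma_j}}\rightharpoonup0$ in $W^{1,p}_0(B_r)$, and the supports of $\phi_j$ and $\psi$ are disjoint. Comparing $u_j$ with $u+\phi_j+\psi$ in $B_{\sigma_j}$, we get
\[
\int_{B_{\sigma_j}}[F(Du_j)-F(Du)]\le\int[F(Du+D\psi)-F(Du)]-\langle\mu,\psi\rangle+c\int\Psi(|D\phi_j|)+o(1).
\]
By \eqref{support} and weak convergence, the left-hand side is at least $c^{-1}\int_{B_{r/2}}\Phi(|Du_j-Du|)-o(1)$. Therefore, with $c$ independent of the ball, of $\psi$ and of the subsequence,
\begin{equation}\label{super}
c^{-1}|B_r|\,\bar e(B_{r/2})\le\int[F(Du+D\psi)-F(Du)]-\langle\mu,\psi\rangle+c|B_r|\,\bar e(B_r)^{\frac n{n-1}}.
\end{equation}

By Lemma \ref{entry}(b) we can choose $B_{2\rr}(x_0)\subset B'$ and the subsequence so that $\bar e(B_{2\rr}(x_0))$ is as small as we like. Iterating \eqref{super} with $\psi=0$ then gives $\bar e(B_{2^{-k}\rr}(x))\to0$, uniformly for $x\in B_\rr(x_0)$. Covering $B_\rr(x_0)$ by $c2^{kn}$ of these balls, we find $\bar e(B_\rr(x_0))=0$.

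Now \eqref{super} on $B_\rr(x_0)$, applied to small multiples of $\pm\psi$, shows that $-\dv\partial F(Du)=f\nu$ in $B_{\rr/4}(x_0)$. Since $x_0\in S$, this ball contains a point of $P_0$. This contradicts the choice of $f$.\qed

\section{Failure of the pointwise estimate}

We prove Theorem \ref{t3}. Since $m<2n/(n+2)$, we can fix $\eps\in(0,1)$ with
\[
\gamma:=\frac n2(1+\eps)<\frac nm-1 .
\]

\emph{Step 1: the integrand.} For $z\in\R^{n\times n}$ put $T(z):={\rm tr}\,z$ and $b(z):=\sqrt{n/(n-1)}\,|z-T(z)I/n|$. In the $(b,T)$-plane, take the trapezoid $\{|b|\le1+T,\ -7/8\le T\le3\eps^{-2}\}$ and round its corners slightly and symmetrically. We obtain a smooth convex body, whose boundary contains the segment $\{b-T=1,\ 1/4\le b\le2\eps^{-2}\}$.

Its gauge is convex, even in $b$, and independent of $b$ in a cone around the axis $b=0$. Let $\mathsf g(z)$ be this gauge evaluated at $(b(z),T(z))$. Then $\mathsf g$ is convex, positively $1$-homogeneous, smooth away from the origin and comparable to $|z|$. It equals $b-T$ on the cone over the segment.

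Choose a smooth function $h$ with $h=0$ on $(-\infty,1]$, $0\le4h''\le\eps^{-2}-1$, and $4h''=\eps^{-2}-1$ on $[2,\infty)$. The integrand
\[
F(z):=\tfrac12|z|^2+h(\mathsf g(z))
\]
has all the properties stated in the theorem.

\emph{Step 2: a radial solution.} The relation $Y=\ell+4h'(\ell)$ defines $\ell$ as a smooth $1$-Lipschitz function of $Y$. For $Y\ge0$ it satisfies $\eps^2Y\le\ell\le\min\{Y,\eps^2Y+2\}$. Let $(X,Y)$ be the global solution of
\begin{equation}\label{ode}
\dot X=\frac n2(X+\ell),\qquad\dot Y=\frac n2(X+Y),\qquad X=Y=\ell=e^{nt}\ \text{ for }t\le0.
\end{equation}
All three functions are positive. Since $\dot Y-\dot X\ge0$, we have $X\le Y\le\eps^{-2}\ell$. Also
\[
\frac d{dt}(X+\eps Y)\le\gamma(X+\eps Y)+n .
\]
Hence $X$, $\dot X$ and $\ddot X$ are $O(e^{\gamma t})$ for $t\ge0$.

Put $r=|x|$, $t=-\log r$, $\hat x=x/r$ and $U(x):=X(t)\,x/n$. Then
\begin{equation}\label{size}
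|D^iU(x)|\le c|x|^{1-i-\gamma}\qquad\text{for }0<|x|\le1,\ i=0,1,2.
\end{equation}
We have $DU=(XI-\dot X\,\hat x\otimes\hat x)/n$. So $b(DU)=(X+\ell)/2$ and $T(DU)=(X-\ell)/2$. The point $(b,T)/\ell$ lies in the interior of the segment of Step 1. Therefore
\[
\mathsf g(DU)=\ell,\qquad\partial\mathsf g(DU)=-\frac n{n-1}\Big(\hat x\otimes\hat x-\frac In\Big)-I .
\]
With $y:=h'(\ell)$, a direct computation gives
\[
\dv DU=-\frac{\dot X-\dot\ell}{2r}\,\hat x,\qquad\dv\big(y\,\partial\mathsf g(DU)\big)=\frac{2\dot y-ny}r\,\hat x .
\]
Since $Y=\ell+4y$, the sum equals $(\dot Y-\dot X-2ny)\hat x/(2r)$, which vanishes by \eqref{ode}. Thus $\dv\partial F(DU)=0$ in $\R^n\setminus\{0\}$. For $|x|\ge1$ we have $U=x/(n|x|^n)$. In particular $DU\in L^2(\R^n\setminus B_1)$ and $|DU(e_1)|=\sqrt{(n-1)/n}\ge1/2$.

\emph{Step 3: cutting off and rescaling.} Let $\chi$ be smooth, equal to zero near the origin and to one outside $B_1$. For $0<\delta<1/2$ put
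\[
U_\delta:=\chi(\cdot/\delta)\,U,\qquad g_\delta:=-\dv\partial F(DU_\delta).
\]
Both are smooth on $\R^n$. The function $g_\delta$ is supported in $\bar B_\delta$, and $|g_\delta|\le c|D^2U_\delta|\le c\delta^{-1-\gamma}$ there, by \eqref{size}. Hence
\[
\I^{g_\delta}_{1,m}(e_1,\infty)\le c\|g_\delta\|_{L^m}\int_{1/2}^\infty\rr^{-n/m}\,d\rr\le c\,\delta^{n/m-1-\gamma}\to0\qquad\text{as }\delta\to0.
\]
Take $\delta_k\to0$ and set
\[
u_k(x):=\rr_kU_{\delta_k}(e_1+x/\rr_k),\qquad f_k(x):=\rr_k^{-1}g_{\delta_k}(e_1+x/\rr_k).
\]
Then $-\dv\partial F(Du_k)=f_k$, so $u_k$ is a local minimizer by convexity. We have $Du_k(0)=DU(e_1)$ and $\I^{f_k}_{1,m}(0,\infty)=\I^{g_{\delta_k}}_{1,m}(e_1,\infty)\to0$. Finally $\int|Du_k|^2=\rr_k^n\int|DU_{\delta_k}|^2$, which tends to zero if $\rr_k\to0$ fast enough.\qed

\end{document}
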